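\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\begin{document}

\begin{center}
\Large\bf Invariant pencils on rationally connected varieties\\
with a large Brauer group
\end{center}

\centerline{Claude. Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n$ there is a number $N(n)$ with the following property. If the torsion subgroup of $H^3(V,\Z)$ of a smooth rationally connected $n$-fold $V$ has more than $N(n)$ elements, then $V$ carries a non-constant rational function which is invariant under all birational automorphisms and constant on the fibers of all Mori fiber structures. The proof moves Brauer classes down a tower of Mori fibrations and shows that the bottom of the tower is birationally invariant.
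\end{abstract}

\noindent CONTENTS

\noindent Introduction

0.1. Invariant pencils

0.2. The main result

0.3. An example

0.4. Historical remarks

\noindent 1. Twisted quotients

1.1. Ramification divisors

1.2. Results from the minimal model program

1.3. Three propositions

1.4. Proof of Theorem 2

1.5. Proof of Theorem 1

\noindent 2. Descent of Brauer classes

2.1. A bounded family

2.2. The bound for residues

2.3. Descent along a Mori fibration

\noindent 3. Exclusion of horizontal structures

3.1. Contractions of bounded varieties

3.2. Start of the proof of Proposition 1.3

3.3. Two thresholds

3.4. Constructing a new horizontal structure

\noindent References

\section*{Introduction}

This paper gives a topological condition which forces all birational automorphisms and all Mori fiber structures of a rationally connected variety to respect one pencil. The condition applies in every dimension and involves no assumption on equations, fibers or general position. The precise statements are in Sec. 0.2.

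\subsection{Invariant pencils}

Varieties are defined over $\C$ unless another field is named. A {\it fibration} is a dominant rational map $q\colon Z\dto T$ with geometrically irreducible generic fiber. We identify it with the subfield $\C(T)\subset\C(Z)$, which is algebraically closed in $\C(Z)$. A fibration is {\it rationally connected} if its general fiber is birational to a smooth projective rationally connected variety, possibly a point. Given a second fibration $\pi\colon Z\dto B$, we say that $q$ is {\it defined over} $B$ if $\C(B)\subset\C(T)$. Equivalently, $\pi$ is constant on a general fiber of $q$. Otherwise $q$ is {\it horizontal}.

A {\it Fano structure} on a variety $V$ is a fibration $V\dto T$ whose generic fiber is birational over $\C(T)$ to a Fano variety with canonical singularities. Every birational map from $V$ to a Mori fiber space gives one.

{\bf Definition 0.1.} A fibration $\pi\colon V\dto\PP^1$ is an {\it invariant pencil} if

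(i) every Fano structure on $V$ is defined over $\PP^1$;

(ii) the group $\Bir V$ preserves the subfield $\C(\PP^1)$ and acts on it through a finite group.

The fibers of $\pi$ are not required to be rationally connected.

The method of maximal singularities establishes such properties for explicitly given varieties. For instance, Pukhlikov [25] shows that a general, sufficiently twisted pencil of Fano double hypersurfaces of index one is birationally superrigid, and that its Galois involution generates $\Bir V$. In results of that kind the pencil is given in advance and the proof depends on the local geometry of its fibers. We ask instead whether an invariant of $V$ alone can force an invariant pencil to exist.

\subsection{The main result}

Let $V$ be a smooth projective rationally connected variety. It is simply connected and has no non-zero holomorphic forms of positive degree, so the classical constructions of fibrations give nothing. Its Brauer group, however, may be non-trivial. This is a finite group and a stable birational invariant, and
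$$
\Br V\cong H^3(V,\Z)_{\rm tors},
$$
see [1,11]. In particular, it does not change under smooth deformations.

{\bf Theorem 1.} {\it For every $n\geq1$ there is a number $N(n)$ such that every smooth projective rationally connected variety $V$ of dimension $n$ with
$$
|\Br V|>N(n)
$$
has an invariant pencil. In particular, $V$ carries a non-constant $\Bir V$-invariant rational function.}

{\bf Corollary 0.1.} {\it Let $V$ be a smooth projective rationally connected $n$-fold.

{\rm(i)} If some group of automorphisms of some birational model of $V$ has a Zariski dense orbit, then $|\Br V|\leq N(n)$.

{\rm(ii)} The same bound holds if the fields $\C(T)$, for all Mori fiber structures $V\dto T$, have only the constants in common.

{\rm(iii)} If $|\Br V|>N(n+k)$, then some non-constant function $f\in\C(V)$ is invariant under the whole group $\Bir(V\times\PP^k)$.}

Parts (i) and (ii) are immediate. For (iii), apply Theorem 1 to $V\times\PP^k$. This variety has the same Brauer group as $V$, and its projection to $V$ is a Fano structure.

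We deduce Theorem 1 from the construction behind the following result, which holds for all rationally connected varieties.

{\bf Theorem 2.} {\it With the same number $N(n)$, every smooth projective rationally connected $n$-fold $V$ has a rationally connected fibration $\rho\colon V\dto B$ such that

{\rm(i)} the classes pulled back from $\Br\C(B)$ form a subgroup of index at most $N(n)$ in $\Br V$;

{\rm(ii)} every Fano structure on $V$ is defined over $B$;

{\rm(iii)} the subfield $\C(B)$ is preserved by $\Bir V$.}

In Section 1 we reduce both theorems to three propositions. Two of them are proved in Section 2 and the third in Section 3.

{\bf Remark.} The proof gives no explicit value of $N(n)$, and Corollary 0.1(iii) is not uniform in $k$. The condition of Theorem 1 is sufficient but not necessary. In particular, the theorem says nothing when $\Br V=0$, and it does not reprove [25].

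\subsection{An example}

Let $S\to\PP^1$ be a rational elliptic surface with a section of infinite order. Choose $s$ smooth fibers and a connected \'etale double cover of each. There is a unique class $\alpha\in\Br\C(S)$ having exactly these residues. It defines a conic bundle $V\to S$ with $V$ smooth, and $\Br V\supset(\Z/2\Z)^{s-1}$ because the ramification curves are disjoint [1]. So the hypothesis of Theorem 1 is satisfied by $V\times\PP^{n-3}$ for every $n\geq3$ and large $s$.

Translation by the section preserves the residues of $\alpha$. Hence it preserves $\alpha$ and lifts to a birational automorphism of $V$. Together with the automorphisms of the generic conic and of $\PP^{n-3}$, this shows that every invariant function lies in $\C(\PP^1)$. Thus no lower bound on $|\Br V|$ can guarantee two algebraically independent invariants. Moreover $\Br\C(\PP^1)=0$, so the base in Theorem 2 cannot in general be replaced by the base of the pencil.

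\subsection{Historical remarks}

Artin and Mumford [1] introduced the torsion of $H^3$ as an obstruction to rationality. The model for our statement is the theorem of Castelnuovo and de Franchis, in which cohomology classes produce a pencil.

The closest earlier result is Sarkisov's theorem [26]: a standard conic bundle with $|4K_S+\Delta|\neq\emptyset$ has a unique conic bundle structure. Proposition 1.3 below is a statement of the same nature, with an unspecified constant in place of $4$. Krylov [22] and Koll\'ar [21] used twisted fibrations to find rationally connected varieties which are not birational to varieties of Fano type, or to Calabi--Yau pairs. All these results start from a given fibration.

In the opposite direction, Bogomolov, Karzhemanov and Kuyumzhiyan [6] conjectured that for a unirational $V$ some $V\times\PP^k$ has an infinitely transitive model. By Corollary 0.1, any such $k$ satisfies $N(n+k)\geq|\Br V|$.

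Several ideas in the proof come from elsewhere. The use of the ramification of a Brauer class as a boundary in the minimal model program is due to Chan and Ingalls [7]. It was extended to higher dimensions in [8,15], where the resulting Kodaira dimension is shown to be a birational invariant. Section 3 follows the approach of Hacon and McKernan [16], who obtain Sarkisov links from the boundary of a two-dimensional family of adjoint divisors. Induction over Mori fibrations combined with boundedness of Fano varieties was applied to birational automorphisms by Prokhorov and Shramov [24]. To these we add a uniform bound for residues (Proposition 1.1) and a twistedness condition imposed on all subgroups of bounded index at once (Definition 1.2). Together they yield an invariant function without any form of abundance.

\section{Twisted quotients}

\subsection{Ramification divisors}

A {\it model} is normal and projective. A {\it contraction} is a projective morphism of normal varieties which is a fibration. A pair with effective boundary is {\it $\delta$-lc} if all its log discrepancies, including those of non-exceptional divisors, are at least $\delta$. Throughout, $\delta$ is rational and $0<\delta\leq\frac12$. We write snc for simple normal crossing. An snc pair on a smooth variety with coefficients at most $1-\delta$ is $\delta$-lc.

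For the following facts on Brauer groups see [11]. A prime divisor $P$ on a model of $Z$ defines a residue homomorphism
$$
\partial_P\colon\Br\C(Z)\to H^1(\C(P),\Q/\Z).
$$
The Brauer group of a smooth variety over a field of characteristic zero consists of the classes over its function field with no residue along its prime divisors. If $Z$ is smooth and projective, the classes in $\Br Z$ have no residue on any model.

Let $\cA\subset\Br\C(Z)$ be a finite subgroup. We call $P$ {\it ramified} if $\partial_P\cA\neq0$. On a model $X$ there are finitely many ramified prime divisors. Their reduced sum is denoted by $\Delta_X(\cA)$. We use the same notation on the generic fiber of a contraction of $X$.

If a class is pulled back by a fibration $Z\dto B$, it has no residue along divisors which dominate $B$. For the other divisors we have the following.

{\bf Lemma 1.1.} {\it Let $p\colon X\to Z$ be a contraction and $P\subset Z$ a prime divisor. Assume that the scheme-theoretic fiber of $p$ over the generic point of $P$ is geometrically integral. Then its closure $Q$ is a prime divisor, and $\partial_P\alpha\neq0$ implies $\partial_Q(p^*\alpha)\neq0$.}

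{\bf Proof.} The morphism $p$ is flat over the generic point of $P$, so $Q$ is a divisor. It has multiplicity one over $P$. Therefore $\partial_Q(p^*\alpha)$ is the restriction of the character $\partial_P\alpha$ to $\C(Q)$. Restriction of characters is injective, because $\C(P)$ is algebraically closed in $\C(Q)$. Q.E.D.

\subsection{Results from the minimal model program}

We use the following four theorems.

{\bf Theorem A} ([5], Theorems 1.2 and D, Corollaries 1.3.3 and 3.9.2). {\it Let $(Z,\Phi)$ be a $\Q$-factorial klt pair, projective over $U$, where $\Phi$ is an $\R$-divisor.

{\rm(i)} If $K_Z+\Phi$ is not pseudoeffective over $U$, then some minimal model program over $U$ ends with a Mori fiber space.

{\rm(ii)} If $\Phi$ is big and $K_Z+\Phi$ is pseudoeffective over $U$, then $K_Z+\Phi$ is $\R$-linearly equivalent over $U$ to an effective divisor. The pair has a log terminal model over $U$, whose log canonical divisor is semiample over $U$.}

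{\bf Theorem B} ([4], Theorem 1.1 and Corollary 1.2). {\it Fix $n$ and $\delta$, and work over an algebraically closed field of characteristic zero. The projective varieties $Y$ of dimension at most $n$ admitting a big boundary $\Phi$, with $(Y,\Phi)$ $\delta$-lc and $K_Y+\Phi\sim_\R0$, form a bounded family.}

We also use the standard consequence of Theorem B and effective base point freeness (see [3,20]). There is an integer $a=a(n,\delta)\geq2$ such that for every $\delta$-lc variety $Y$ of dimension at most $n$ with $-K_Y$ nef and big, the divisor $-aK_Y$ is Cartier, base point free and of bounded degree. If $Y$ is Fano, it is very ample.

A variety is of {\it Fano type} over $S$ if it has a klt boundary $\Lambda$ with $-(K+\Lambda)$ ample over $S$. A {\it klt $a$-complement} on $Y$ is a divisor $R\in|-aK_Y|$ such that $(Y,\frac1aR)$ is klt.

{\bf Theorem C} ([9], Theorems 1.2 and 1.5; see also [18]). {\it Let ${\mathcal Y}\to S$ be a contraction. Assume that the fibers over a Zariski dense set of points are of Fano type and have klt $a$-complements for a fixed $a$. After a dominant generically finite base change and a shrinking of $S$, the variety ${\mathcal Y}$ is of Fano type over $S$, and for all $s\in S$ the restriction $N^1({\mathcal Y}/S)\to N^1({\mathcal Y}_s)$ is an isomorphism which identifies the nef cones.}

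{\bf Theorem D.} {\it Let $B$ be smooth and projective, and let $\Theta$ be an snc $\Q$-divisor with coefficients in $[0,1)$.

{\rm(i)} If $B$ is rationally connected and $K_B+\Theta$ is pseudoeffective, then $K_B+\Theta$ is $\Q$-linearly equivalent to an effective divisor.

{\rm(ii)} Let $l\Theta$ be integral and regard $W=H^0(B,l(K_B+\Theta))$ as a space of rational $l$-canonical forms. The group of birational automorphisms of $B$ preserving $W$ has finite image in ${\rm GL}(W)$.}

Part (i) is [13, Theorem 4.1]. The two ACC conjectures assumed there were proved in [17]. Part (ii) is [12, Theorem 3.9].

Finally, klt Fano varieties are rationally connected [27], and a composition of rationally connected fibrations is rationally connected [14].

\subsection{Three propositions}

Fix a smooth projective rationally connected variety $V$ of dimension $n\geq1$. A {\it quotient} of $V$ is a rationally connected fibration $\sigma\colon V\dto Z$. The variety $Z$ is then rationally connected. If $Z$ and $B$ are quotients with $\C(B)\subset\C(Z)$, then $Z\dto B$ is a rationally connected fibration. For a quotient $Z$ set
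$$
\cB(Z)=\{\alpha\in\Br\C(Z)\mid\sigma^*\alpha\in\Br V\}.
$$

{\bf Proposition 1.1.} {\it There is an integer $d=d(n)$ such that $|\partial_P\cB(Z)|\leq d$ for every quotient $Z$ and every prime divisor $P$ on any model of $Z$.}

It follows that $\cB(Z)$ is finite. Indeed, make $\sigma$ a morphism of smooth models. By Lemma 1.1, the classes in $\cB(Z)$ can have residues only along the finitely many divisors over which the fiber is not geometrically integral. The classes without residues lie in the finite group $\Br Z$.

{\bf Definition 1.1.} Let $Z$ be a variety and $\cA\subset\Br\C(Z)$ a finite subgroup. A {\it $\delta$-Fano structure} on $(Z,\cA)$ is a contraction $q\colon X\to T$ of a model of $Z$, whose generic fiber $\Gamma$ carries a $\Q$-divisor $\Xi$ such that
$$
(\Gamma,\Xi)\ \mbox{is $\delta$-lc},\qquad -(K_\Gamma+\Xi)\ \mbox{is ample},\qquad \Xi\geq\delta\Delta_\Gamma(\cA).
$$

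Such a contraction is also a $\delta$-Fano structure for every subgroup of $\cA$.

{\bf Definition 1.2.} Let $m\geq2$ be an integer. A quotient $Z$ is {\it $m$-twisted} if the divisor
$$
K_X+\frac1m\Delta_X(\cA)
$$
is pseudoeffective for every smooth model $X$ of $Z$ and every subgroup $\cA\subset\cB(Z)$ of index at most $m$. A point is $m$-twisted for all $m$.

{\bf Proposition 1.2.} {\it There is a number $c(n,m)\geq1$ with the following property. If a quotient $Z$ is not $m$-twisted, then there are a subgroup $\cA\subset\cB(Z)$ of index at most $m$ and a $\frac1m$-Fano structure $X\to T$ on $(Z,\cA)$ such that $T$ is a quotient of $V$, $\dim T<\dim Z$, and the image of $\cB(T)$ has index at most $c(n,m)$ in $\cB(Z)$.}

{\bf Proposition 1.3.} {\it There is a number $\varepsilon(n,\delta)>0$ with the following property. Let $\pi\colon Z\dto B$ be a rationally connected fibration with $\dim Z\leq n$, and let $\cA\subset\Br\C(B)$ be a finite subgroup. Assume that for some $0<\varepsilon\leq\varepsilon(n,\delta)$ the divisor $K+\varepsilon\Delta(\cA)$ is pseudoeffective on every smooth model of $B$. Then every $\delta$-Fano structure on $(Z,\pi^*\cA)$ is defined over $B$.}

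{\bf Proofs} are given in Sections 2 and 3.

\subsection{Proof of Theorem 2}

Choose integers $m_0\leq m_1\leq\dots\leq m_n$, depending only on $n$, such that
\begin{equation}\label{scale}
m_0\geq\max\{2,d\},\qquad \frac1{m_{i+1}}\leq\varepsilon\Bigl(n,\frac1{m_i}\Bigr),
\end{equation}
and set
$$
N(n)=\prod_{i=0}^{n-1}c(n,m_i).
$$
Start with $Z_0=V$. If $Z_i$ is $m_i$-twisted, stop. Otherwise Proposition 1.2 gives a subgroup $\cA_i\subset\cB(Z_i)$ of index at most $m_i$ and a $\frac1{m_i}$-Fano structure on $(Z_i,\cA_i)$. Let $Z_{i+1}$ be its base. The dimension drops at each step, so we obtain a tower of quotients
$$
V=Z_0\dto Z_1\dto\dots\dto Z_r=B,\qquad r\leq n,
$$
in which $B$ is $m_r$-twisted. We have $r\geq1$, since $\cB(V)=\Br V$ is unramified and $K_V$ is not pseudoeffective. Let $\rho$ be the composite map. Multiplying the indices in Proposition 1.2 gives claim (i).

The group $\rho^*\cB(B)\subset\Br V$ is unramified on every model of $V$. Hence every Fano structure on $V$ is a $\frac1{m_0}$-Fano structure for this group, with $\Xi=0$. By (\ref{scale}) we have $1/m_r\leq\varepsilon(n,1/m_0)$, so Proposition 1.3 gives claim (ii).

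To prove (iii), take $\psi\in\Bir V$ and let $B'$ be the quotient defined by the subfield $\psi^*\C(B)$. It is $m_r$-twisted, because $\psi^*$ preserves $\Br V$. We show by induction that
$$
\C(B')\subset\C(Z_i),\qquad i=0,\dots,r.
$$
This is clear for $i=0$. Assume it for some $i<r$, and let $\pi\colon Z_i\dto B'$ be the corresponding rationally connected fibration. We have $\pi^*\cB(B')\subset\cB(Z_i)$. The preimage $\cA\subset\cB(B')$ of $\cA_i$ has index at most $m_i\leq m_r$. Therefore $K+\frac1{m_r}\Delta(\cA)$ is pseudoeffective on every smooth model of $B'$.

On the other hand, $Z_i\dto Z_{i+1}$ is a $\frac1{m_i}$-Fano structure for $\pi^*\cA\subset\cA_i$. By (\ref{scale}) and Proposition 1.3 it is defined over $B'$. This completes the induction. Thus $\psi^*\C(B)\subset\C(B)$, and applying this to $\psi^{-1}$ gives equality. Q.E.D.

\subsection{Proof of Theorem 1}

Assume that $|\Br V|>N(n)$ and let $B$ be the quotient just constructed. By Theorem 2(i), $\dim B>0$. Choose a smooth model of $B$ on which $\Delta=\Delta_B(\cB(B))$ is snc, and set $\varepsilon=1/m_r\leq\frac12$.

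{\bf Lemma 1.2.} {\it For some positive multiple $l$ of $m_r$, the space
$$
W=H^0(B,l(K_B+\varepsilon\Delta))
$$
has dimension at least two.}

{\bf Proof.} Since $B$ is $m_r$-twisted, Theorem D(i) gives an effective divisor $E\sim_\Q K_B+\varepsilon\Delta$. The class $K_B$ is not pseudoeffective, so $E-\varepsilon\Delta$ is not effective. Hence some component $P$ of $\Delta$ has coefficient less than $\varepsilon$ in $E$.

Let $\cA\subset\cB(B)$ be the kernel of $\partial_P$. By Proposition 1.1 its index is at most $d\leq m_r$. Using twistedness and Theorem D(i) again, we find an effective divisor $E'\sim_\Q K_B+\varepsilon\Delta_B(\cA)$. The divisor
$$
E'+\varepsilon(\Delta-\Delta_B(\cA))
$$
is effective and $\Q$-linearly equivalent to $E$. It contains $P$ with coefficient at least $\varepsilon$, so it differs from $E$. Q.E.D.

An snc pair with coefficients at most $\frac12$ is canonical. So a form in $W$ has no pole along any divisor which is exceptional over $B$. Consequently, $W$ is the space of rational $l$-canonical forms which, on every smooth model of $B$, have poles of order at most $l\varepsilon$ along the ramified divisors and no other poles. This description depends only on the field $\C(B)$ and the group $\cB(B)$. Both are preserved by $\Bir V$, by Theorem 2(iii).

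Hence $\Bir V$ acts on $W$, and by Theorem D(ii) it acts through a finite group. Let $g$ be the ratio of two linearly independent forms in $W$. The orbit of $g$ is finite and $g$ is not constant. Therefore some elementary symmetric function $f$ of this orbit is not constant. The function $f\in\C(B)$ is $\Bir V$-invariant.

The algebraic closure of $\C(f)$ in $\C(V)$ is the function field of a curve dominated by $V$, that is, of $\PP^1$. It is a finite extension of $\C(f)$, so $\Bir V$ acts on it through a finite group. It is contained in $\C(B)$, so every Fano structure is defined over $\PP^1$ by Theorem 2(ii). Thus $V\dto\PP^1$ is an invariant pencil. Q.E.D.

\section{Descent of Brauer classes}

\subsection{A bounded family}

Let $G$ be a geometrically integral $\frac12$-lc Fano variety of dimension at most $n$ over a field $L$ of characteristic zero. By Theorem B, the divisor $H=-aK_G$ embeds $G$ over $L$ as a subvariety of bounded degree in a projective space of bounded dimension. So $G$ gives an $L$-point of one of finitely many Hilbert schemes over $\Q$.

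By resolution of the generic fiber and Noetherian induction, the locus of geometrically integral subvarieties in these Hilbert schemes has a finite stratification over which the universal family has a simultaneous resolution. Rational connectedness is constant in connected smooth projective families [19, IV.3.11]. Keep the strata over which the resolved fibers are rationally connected. We obtain a smooth projective morphism
$$
{\mathcal G}\to S
$$
of schemes of finite type over $\Q$, with rationally connected geometric fibers, and an integer $e=e(n)$. They have the following property. For every $G/L$ as above,
$$
(-K_G)\cdot H^{\dim G-1}\leq e,
$$
and there are a point $s\in S(L)$ and a birational morphism $\widetilde G={\mathcal G}_s\to G$ with at most $e$ exceptional prime divisors.

{\bf Lemma 2.1.} {\it The order of the cokernel of $\Br L\to\Br\widetilde G$ is bounded by a number $b=b(n)$.}

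{\bf Proof.} By the Hochschild--Serre spectral sequence, this order is at most
$$
|H^1(L,\Pic\widetilde G_{\bar L})|\cdot|\Br\widetilde G_{\bar L}|.
$$
The variety $\widetilde G_{\bar L}$ is rationally connected. So its Picard group is free of rank $h=b_2$, and its Brauer group is the torsion of the third cohomology. Both take finitely many values in the family ${\mathcal G}/S$. The Galois group acts on the Picard group through a finite group $\Pi\subset{\rm GL}_h(\Z)$, whose order is bounded in terms of $h$. The first factor equals $|H^1(\Pi,\Z^h)|\leq|\Pi|^h$. Q.E.D.

{\bf Lemma 2.2.} {\it There is an integer $d_0=d_0(n)$ such that, for every field $\kappa$ of characteristic zero and every $s\in S(\kappa((t)))$, the variety ${\mathcal G}_s$ has a point over $\kappa'((t))$ for some extension $\kappa'/\kappa$ of degree at most $d_0$.}

{\bf Proof.} Suppose not. Then for each $j\geq1$ there are a field $L_j=\kappa_j((t))$ and a point $s_j\in S(L_j)$ such that ${\mathcal G}_{s_j}$ has no point over an unramified extension of degree at most $j$. Let $L$ be a non-principal ultraproduct of the valued fields $L_j$, and let $s\in S(L)$ be the point defined by the $s_j$.

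The maximal unramified extension $L^{\rm ur}$ is henselian. Its residue field is algebraically closed of characteristic zero, and its value group is an ultrapower of $\Z$. By the Ax--Kochen--Ershov theorem [2], $L^{\rm ur}$ is elementarily equivalent to $\C((t))$.

Every smooth projective rationally connected variety over $\C((t))$ has a rational point. This consequence of [14] is [10, Th\'eor\`eme 7.5]. Surjectivity of ${\mathcal G}\to S$ on rational points is a first-order property of a field of characteristic zero. It therefore holds over $L^{\rm ur}$.

Thus ${\mathcal G}_s$ has a point over $L[x]/(\varphi)$, where $\varphi$ is a monic polynomial of some degree $k$ with integral coefficients and irreducible reduction. For fixed $k$ this is a first-order condition on $s$. By {\L}o\'s's theorem it holds for $s_j$ for infinitely many $j$, which is impossible for $j\geq k$. Q.E.D.

\subsection{The bound for residues}

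We prove Proposition 1.1 with $d=d_0^n$. Set $K=\C(Z)$ and $\kappa=\C(P)$, and identify the completion of $K$ at $P$ with $\kappa((t))$.

By Theorem A(i), applied repeatedly over $Z$ with zero boundary, the map $\sigma$ is a composition
$$
V=V_0\dto V_1\dto\dots\dto V_k=Z,\qquad k\leq n,
$$
of fibrations birational to terminal Mori fiber spaces. Let $F_i$ be the generic fiber of $V_i\dto Z$. It is a geometrically integral $K$-variety, defined up to birational equivalence.

We claim that $F_i$ has a Zariski dense set of points over some field $\kappa_i((t))$ with $[\kappa_i:\kappa]\leq d_0^{k-i}$. Density does not depend on the birational model. By the implicit function theorem, it follows from the existence of one smooth point.

The claim is trivial for $i=k$. Assume it for $i+1$. For suitable models, $F_i\to F_{i+1}$ is flat with terminal Fano fibers over a smooth dense open set. Choose a $\kappa_{i+1}((t))$-point of this set and let $G$ be the fiber over it. By Lemma 2.2, $\widetilde G$ has a point, and hence a dense set of points, over an unramified extension of degree at most $d_0$. So $G$ has a smooth point over this extension, and it is a smooth point of $F_i$. This proves the claim.

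Replace $V$ by a smooth model on which $\sigma$ is a morphism. We have found a point of its generic fiber over $L=\kappa_0((t))$, where $[\kappa_0:\kappa]\leq d$. Since $V$ is projective, this point extends to a morphism ${\rm Spec}\,\kappa_0[[t]]\to V$. For $\alpha\in\cB(Z)$, pull back the class $\sigma^*\alpha\in\Br V$ by this morphism. We see that $\alpha_L$ comes from $\Br\kappa_0[[t]]$, so its residue vanishes. As $L$ is unramified over $\kappa((t))$, this means that
$$
\partial_P\alpha\in\ker\bigl(H^1(\kappa,\Q/\Z)\to H^1(\kappa_0,\Q/\Z)\bigr).
$$
This kernel is dual to the Galois group of the maximal abelian subextension of $\kappa_0/\kappa$. Its order is at most $d$. Q.E.D.

\subsection{Descent along a Mori fibration}

We prove Proposition 1.2. By assumption, there is a subgroup $\cA\subset\cB(Z)$ of index at most $m$ such that $K+\frac1m\Delta(\cA)$ is not pseudoeffective on some smooth model. Pseudoeffectivity is preserved by push-forward, so this divisor is not pseudoeffective on any higher model. We may therefore assume that $\Delta(\cA)$ is snc. The pair is then $\frac12$-lc.

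Theorem A(i) gives a Mori fiber space $X\to T$ for the $\frac12$-lc pair $(X,\frac1m\Delta_X(\cA))$. It is a $\frac1m$-Fano structure on $(Z,\cA)$. Since $X$ is $\Q$-factorial of relative Picard number one, the generic fiber $G$ is a $\frac12$-lc Fano variety over $L=\C(T)$. In particular, $T$ is a quotient of $V$.

In the notation of Sec. 2.1,
$$
\Delta_G(\cA)\cdot H^{\dim G-1}<m(-K_G)\cdot H^{\dim G-1}\leq me.
$$
Hence at most $(m+1)e$ prime divisors on $\widetilde G$ are ramified for $\cA$. Each of them is a prime divisor on a model of $Z$. By Proposition 1.1, the subgroup $\cA\cap\Br\widetilde G$ has index at most $d^{(m+1)e}$ in $\cA$. By Lemma 2.1, a further subgroup of index at most $b$ consists of classes pulled back from $\Br L$. A class in $\Br L$ whose pull-back lies in $\cB(Z)$ belongs to $\cB(T)$ by definition. So we may take
$$
c(n,m)=m\,d^{(m+1)e}\,b.
$$
Q.E.D.

\section{Exclusion of horizontal structures}

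We prove Proposition 1.3 by induction on $n$. From a horizontal structure on $Z$ we construct another one on a variety of smaller dimension which is still fibered over $B$. The following lemma controls the singularities and the ramification in this step.

\subsection{Contractions of bounded varieties}

{\bf Lemma 3.1.} {\it For all $n$ and $\delta$ there is a rational number $\delta'=\delta'(n,\delta)\in(0,\frac12]$ with the following property. Let $(Y,\Phi)$ be a projective $\delta$-lc pair of dimension at most $n$, where $K_Y$ is $\Q$-Cartier, $\Phi$ is big and $K_Y+\Phi\sim_\R0$. Let $\Sigma$ be a reduced divisor with $\Phi\geq\delta\Sigma$, and let $p\colon Y\to\Gamma$ be a contraction. Denote by $\Sigma_\Gamma$ the sum of the prime divisors $P\subset\Gamma$ such that either $P$ is the image of a component of $\Sigma$, or the fiber over the generic point of $P$ is not geometrically integral.

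Then there is a $\Q$-divisor $\Xi\geq\delta'\Sigma_\Gamma$ such that $(\Gamma,\Xi)$ is $\delta'$-lc and $-(K_\Gamma+\Xi)$ is ample.}

{\bf Proof.} The variety $Y$ is of Fano type. We first check that it has a klt $a$-complement with $a=a(n,\delta)$. Take a small $\Q$-factorialization and run the minimal model program for $-K$. It ends with a variety $Y^+$ with $-K_{Y^+}$ nef and big. All steps are crepant for $K+\Phi$, so $Y^+$ is $\delta$-lc. A general member of the free system $|-aK_{Y^+}|$ is a klt $a$-complement. Its crepant transform on $Y$ is effective, because the steps are $(-K)$-negative. This is the required complement.

Suppose the lemma is false. Choose data $(Y_j,\Phi_j,\Sigma_j,p_j\colon Y_j\to\Gamma_j)$ for which the conclusion fails with $\delta'=1/j$. By Theorem B, after passing to a subsequence, the $Y_j$ are fibers ${\mathcal Y}_{s_j}$ of a flat projective family over a variety $S$. Replace $S$ by a minimal closed subset which contains $s_j$ for infinitely many $j$. Then every proper closed subset contains $s_j$ for only finitely many $j$. We are therefore free to shrink $S$, to make generically finite base changes and to pass to subsequences.

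In particular, we may assume that the conclusions of Theorem C hold. The relative nef cone of ${\mathcal Y}/S$ is then rational polyhedral, and its rational classes are semiample over $S$. We may assume that the pull-backs of ample classes under the $p_j$ all lie in the relative interior of one face. Let $p\colon{\mathcal Y}\to{\mathcal T}$ be the contraction over $S$ defined by this face. After shrinking $S$, it restricts to a contraction of every fiber. On $Y_j$ it contracts the same curves as $p_j$, so it coincides with $p_j$, and $\Gamma_j={\mathcal T}_{s_j}$.

The image of a variety of Fano type under a contraction is of Fano type [23, Lemma 2.8]. Hence, after shrinking $S$, there is a klt $\Q$-boundary $\Lambda$ on ${\mathcal T}$ with $-(K_{\mathcal T}+\Lambda)$ ample over $S$. Shrink $S$ further, so that a log resolution restricts to a log resolution of each fiber. Then all pairs $({\mathcal T}_s,\Lambda_s)$ are $2\gamma$-lc for a fixed $\gamma>0$.

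Fix relatively very ample divisors $H$ on ${\mathcal Y}$ and $H'$ on ${\mathcal T}$, with $H-p^*H'$ relatively ample. We have
$$
\delta\deg_H\Sigma_j\leq\deg_H\Phi_j=\deg_H(-K_{Y_j}),
$$
and the right-hand side is bounded. So the images of the components of $\Sigma_j$ have bounded total $H'$-degree. The fibers of $p$ are geometrically integral outside a proper closed subset of ${\mathcal T}$, which we may assume to contain no ${\mathcal T}_s$. Thus the divisors $\Sigma_{\Gamma_j}$ have degree at most some fixed $k\geq1$. Each of them is contained in a hypersurface section $R_j\in|kH'|_{\Gamma_j}|$.

The hypersurface sections $R$ of degree $k$ of the fibers ${\mathcal T}_s$ form a family of finite type. By log resolution of the generic member and Noetherian induction, there is a rational $\tau>0$ such that all pairs $({\mathcal T}_s,\Lambda_s+2\tau R)$ are log canonical. Decrease $\tau$ so that $-(K_{\mathcal T}+\Lambda)-\tau kH'$ is ample over $S$. Set $\Xi_j=\Lambda_{s_j}+\tau R_j$. By linearity of discrepancies, $(\Gamma_j,\Xi_j)$ is $\gamma$-lc. So the conclusion holds for the $j$-th datum with any $\delta'\leq\min\{\gamma,\tau\}$. This is a contradiction for large $j$. Q.E.D.

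\subsection{Start of the proof of Proposition 1.3}

There is nothing to prove for $n=0$, and we put $\varepsilon(0,\delta)=1$. For $n\geq1$ set
\begin{equation}\label{eps}
\delta_1=\delta'(n,\delta/2),\qquad
\varepsilon(n,\delta)=\min\{\delta/2,\ \varepsilon(n-1,\delta_1)\}.
\end{equation}
From now on, $\Delta$ with a subscript denotes the ramification divisor of the pull-back of $\cA$.

Assume that $q\colon X\to T$ is a horizontal $\delta$-Fano structure, with generic fiber $(\Gamma,\Xi)$. Add to $\Xi$ the divisor $\frac1kH$, where $H$ is a general member of $|-k(K_\Gamma+\Xi)|$ and $k$ is large and divisible. We get a $\delta$-lc pair $(\Gamma,\Xi^+)$ with $K_\Gamma+\Xi^+\sim_\Q0$.

Take $B$ smooth and projective. Choose a smooth model $Z$ with morphisms $\mu\colon Z\to X$ and $\pi\colon Z\to B$. We require the union of the following divisors to be snc: the reduced exceptional divisor $E$ of $\mu$, the strict transform $\widetilde\Xi$ of the closure of $\Xi^+$, and $\Delta_Z$. Let $\Delta^0$ be the sum of the components of $\Delta_Z$ which are not $\mu$-exceptional and do not dominate $T$. Set
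$$
\Lambda=\widetilde\Xi+(1-\delta)E+\delta\Delta^0+R.
$$
Here $R$ is a general effective $\Q$-divisor with small coefficients, $\Q$-linearly equivalent to the pull-back of a sufficiently ample divisor on $T$.

The divisor $\Lambda$ is snc, its coefficients are at most $1-\delta$, and $\Lambda\geq\delta\Delta_Z$. On the generic fiber of $Z\to T$ the support of $\Lambda$ contains that of $\mu^*H$, so $\Lambda$ is big there. On the same fiber $K_Z+\Lambda$ is $\Q$-linearly equivalent to an effective exceptional divisor, because $(\Gamma,\Xi^+)$ is $\delta$-lc. By the choice of $R$, we may thus assume that $\Lambda$ is big and $K_Z+\Lambda$ is pseudoeffective on $Z$. Write
$$
\Lambda=\Theta+M,\qquad\Theta=\frac\delta2\Delta_Z.
$$
Then $M\geq\frac12\Lambda$, so $M$ is effective and big. Let $A$ be the pull-back to $Z$ of a very ample divisor on $B$.

Let $C$ be a general complete intersection curve in a general fiber of $q$. It avoids the singular locus of $X$ and the locus over which $\mu$ is not an isomorphism, so we regard it as a curve on $Z$. These curves cover $Z$. Hence $C$ has non-negative degree on pseudoeffective divisors and positive degree on big ones. Since $q$ is horizontal, $\pi$ is not constant on $C$. Therefore
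\begin{equation}\label{curve}
(K_Z+\Theta+M)\cdot C=0,\qquad M\cdot C>0,\qquad A\cdot C>0.
\end{equation}

If $\pi$ is birational, then $Z$ is a smooth model of $B$. Since $\varepsilon\leq\delta/2$, we get from (\ref{curve}) that $(K_Z+\varepsilon\Delta_Z)\cdot C<0$. This contradicts the hypothesis. So the generic fiber $F$ of $\pi$ has positive dimension.

\subsection{Two thresholds}

Consider the divisors
$$
D(x,y)=K_Z+\Theta+xM+yA.
$$
No ramified divisor dominates $B$, so $\Theta|_F=0$. The class $K_F$ is not pseudoeffective, because $F$ is rationally connected of positive dimension. On the other hand, $D(1,0)$ is pseudoeffective. Thus
$$
x_0=\min\{x\geq0\mid K_F+xM|_F\ \mbox{is pseudoeffective}\}
$$
satisfies $0<x_0\leq1$. By Theorem A(ii) over $B$, the divisor $D(x_0,y)$ is pseudoeffective for large $y$. Set
$$
y_0=\min\{y\geq0\mid D(x_0,y)\ \mbox{is pseudoeffective}\},\qquad D=D(x_0,y_0).
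$$

{\bf Lemma 3.2.} {\it For every $\eta>0$:

{\rm(i)} the divisor $D+\eta A$ is not big;

{\rm(ii)} the divisor $D-\eta A$ is not pseudoeffective.}

{\bf Proof.} If $D+\eta A$ were big, its restriction $K_F+x_0M|_F$ would be big. This contradicts the minimality of $x_0>0$, and (i) follows.

If $y_0>0$, then (ii) follows from the minimality of $y_0$ and the nefness of $A$. Let $y_0=0$. By (\ref{curve}),
$$
0\leq D\cdot C=(x_0-1)\,M\cdot C.
$$
So $x_0=1$ and $D\cdot C=0$. Hence $(D-\eta A)\cdot C<0$. Q.E.D.

\subsection{Constructing a new horizontal structure}

Take a general member $A_k\in|kA|$ for large $k$, and set
$$
\Phi=\Theta+x_0M+\frac{y_0}{k}A_k.
$$
The pair $(Z,\Phi)$ is $\delta$-lc, the boundary $\Phi$ is big, and $K_Z+\Phi\sim_\R D$. By Theorem A(ii) there are a log terminal model $Z\dto Z'$ and a contraction $Z'\to T_1$ such that $D'$ is $\R$-linearly equivalent to the pull-back of an ample $\R$-divisor on $T_1$. Primes denote push-forwards.

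Represent $A$ by an effective divisor. For small $\eta>0$ the pair $(Z',\Phi'+\eta A')$ is klt, and its log canonical divisor is equivalent over $T_1$ to $\eta A'$. Apply Theorem A(ii) to this pair over $T_1$. We get a log terminal model $Z''$ and contractions
$$
Z\dto Z'\dto Z''\stackrel{p}{\longrightarrow}Z_1\stackrel{q_1}{\longrightarrow}T_1,
$$
where $A''$ is equivalent over $T_1$ to the pull-back of a $q_1$-ample divisor. The map $Z'\dto Z''$ is crepant for $K+\Phi$, since this class comes from $T_1$. Neither of the two birational maps extracts a divisor. Therefore
\begin{equation}\label{pair}
(Z'',\Phi'')\ \mbox{is $\delta$-lc},\qquad K_{Z''}+\Phi''\sim_{\R,T_1}0,\qquad \Phi''\geq\frac\delta2\Delta_{Z''},
\end{equation}
and $\Phi''$ is big.

{\bf Lemma 3.3.} {\it {\rm(i)} $\dim Z_1<\dim Z$.

{\rm(ii)} $\C(B)\subset\C(Z_1)$.

{\rm(iii)} $\C(B)\not\subset\C(T_1)$.}

{\bf Proof.} Let $u\colon\widehat Z\to Z$ and $v\colon\widehat Z\to Z'$ be a common resolution, and let $E_i\subset Z$ be the divisors contracted by $Z\dto Z'$. By the definition of a log terminal model, $u^*D\geq v^*D'$ and
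$$
D=u_*v^*D'+\sum e_iE_i,\qquad e_i>0.
$$
Also $A=u_*v^*A'+\sum a_iE_i$ for some real numbers $a_i$.

(i) Suppose that $p$ is birational. Then $A''$ is big over $T_1$, and hence so is $A'$. Since $D'$ is the pull-back of an ample class, $D'+\eta A'$ is big for all small $\eta>0$. For small $\eta$ we also have $e_i+\eta a_i>0$. So $D+\eta A$ is big, contrary to Lemma 3.2(i).

(ii) The divisor $A''$ is numerically trivial on a general fiber $G$ of $p$. Suppose that $\pi$ is not constant on $G$. Then the pull-back of a suitable hyperplane section of $B$ gives an effective divisor equivalent to $A''$ which meets $G$ without containing it. Its restriction to the projective variety $G$ is effective, non-zero and numerically trivial. This is impossible.

(iii) Suppose that $\C(B)\subset\C(T_1)$. Take a resolution $\widehat T\to T_1$ with a morphism to $B$. We may assume that there is a morphism $w\colon\widehat Z\to\widehat T$. Then $v^*D'\sim_\R w^*H_1$ with $H_1$ big, and $u^*A\sim w^*A_1$ for some divisor $A_1$. For small $\eta$ the class $H_1-\eta A_1$ is big. Since $u^*D\geq v^*D'$, the divisor $D-\eta A$ is pseudoeffective. This contradicts Lemma 3.2(ii). Q.E.D.

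By (ii), $\pi$ induces a fibration $\pi_1\colon Z_1\dto B$. It is rationally connected, because its general fiber is dominated by a general fiber of $\pi$. By (iii), the contraction $q_1$ is horizontal.

{\bf Lemma 3.4.} {\it The contraction $q_1\colon Z_1\to T_1$ is a $\delta_1$-Fano structure on $(Z_1,\pi_1^*\cA)$.}

{\bf Proof.} Set $L=\C(T_1)$. Let $Y$ and $\Gamma_1$ be the generic fibers of $Z''$ and $Z_1$ over $T_1$, and set $\Sigma=\Delta_Y$. The field $\bar L$ is isomorphic to $\C$. By (\ref{pair}), Lemma 3.1 applies over $\bar L$ to $(Y,\Phi''|_Y)$, $\Sigma$ and $p\colon Y\to\Gamma_1$, with $\delta/2$ in place of $\delta$.

Let $P\subset\Gamma_1$ be a ramified prime divisor. By Lemma 1.1, either the fiber of $p$ over its generic point is not geometrically integral, or $P$ is the image of a component of $\Sigma$. In both cases all geometric components of $P$ occur in $\Sigma_{\Gamma_1}$. So Lemma 3.1 gives a divisor $\Xi_1\geq\delta_1\Delta_{\Gamma_1}$ over $\bar L$ such that $(\Gamma_1,\Xi_1)$ is $\delta_1$-lc and $-(K_{\Gamma_1}+\Xi_1)$ is ample.

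These three conditions on $\Xi_1$ are convex and Galois invariant. The average of the Galois conjugates of $\Xi_1$ therefore satisfies them, and it is defined over $L$. Q.E.D.

We have constructed a horizontal $\delta_1$-Fano structure on a variety $Z_1$ of dimension at most $n-1$ with a rationally connected fibration over $B$. By (\ref{eps}), $\varepsilon\leq\varepsilon(n-1,\delta_1)$, so this contradicts the induction hypothesis. Proposition 1.3 is proved, and with it Theorems 1 and 2.

\section*{References}

{\small\setlength{\parindent}{0pt}

1. Artin M. and Mumford D., Some elementary examples of unirational varieties which are not rational. Proc. London Math. Soc. {\bf 25} (1972), 75--95.

2. Ax J. and Kochen S., Diophantine problems over local fields. I, II. Amer. J. Math. {\bf 87} (1965), 605--648. See also Ershov Yu.L., On the elementary theory of maximal normed fields. Dokl. Akad. Nauk SSSR {\bf 165} (1965), 21--23.

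3. Birkar C., Anti-pluricanonical systems on Fano varieties. Ann. of Math. {\bf 190} (2019), 345--463.

4. Birkar C., Singularities of linear systems and boundedness of Fano varieties. Ann. of Math. {\bf 193} (2021), 347--405.

5. Birkar C., Cascini P., Hacon C. and McKernan J., Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

6. Bogomolov F., Karzhemanov I. and Kuyumzhiyan K., Unirationality and existence of infinitely transitive models. arXiv:1204.0862.

7. Chan D. and Ingalls C., The minimal model program for orders over surfaces. Invent. Math. {\bf 161} (2005), 427--452.

8. Chan D. et al., The minimal model program for b-log canonical divisors and applications. arXiv:1707.00834.

9. Choi S.R., Li Z. and Zhou C., Variation of cones of divisors in a family of varieties -- Fano type case. arXiv:2504.04109.

10. Colliot-Th\'el\`ene J.-L., Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences. In: Arithmetic Geometry, Lecture Notes in Math. {\bf 2009}, Springer, 2011, 1--44.

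11. Colliot-Th\'el\`ene J.-L. and Skorobogatov A.N., The Brauer--Grothendieck group. Springer, 2021.

12. Fujino O. and Gongyo Y., Log pluricanonical representations and the abundance conjecture. Compos. Math. {\bf 150} (2014), 593--620. arXiv:1104.0361.

13. Gongyo Y., Remarks on the non-vanishing conjecture. arXiv:1201.1128.

14. Graber T., Harris J. and Starr J., Families of rationally connected varieties. J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

15. Grieve N. and Ingalls C., On the Kodaira dimension of maximal orders. arXiv:1611.10278.

16. Hacon C. and McKernan J., The Sarkisov program. J. Algebraic Geom. {\bf 22} (2013), 389--405.

17. Hacon C., McKernan J. and Xu C., ACC for log canonical thresholds. Ann. of Math. {\bf 180} (2014), 523--571.

18. Hacon C. and Xu C., Boundedness of log Calabi--Yau pairs of Fano type. Math. Res. Lett. {\bf 22} (2015), 1699--1716.

19. Koll\'ar J., Rational curves on algebraic varieties. Springer, 1996.

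20. Koll\'ar J., Effective base point freeness. Math. Ann. {\bf 296} (1993), 595--605.

21. Koll\'ar J., Conic bundles that are not birational to numerical Calabi--Yau pairs. arXiv:1605.04763.

22. Krylov I., Rationally connected non-Fano type varieties. arXiv:1406.3752.

23. Prokhorov Yu.G. and Shokurov V.V., Towards the second main theorem on complements. J. Algebraic Geom. {\bf 18} (2009), 151--199.

24. Prokhorov Yu. and Shramov C., Jordan property for Cremona groups. Amer. J. Math. {\bf 138} (2016), 403--418.

25. Pukhlikov A.V., Birationally rigid varieties with a pencil of Fano double covers. I. Sbornik: Mathematics {\bf 195} (2004), no. 7.

26. Sarkisov V.G., On conic bundle structures. Izv. Akad. Nauk SSSR, Ser. Mat. {\bf 46} (1982), no. 2, 371--408.

27. Zhang Q., Rational connectedness of log $\Q$-Fano varieties. J. Reine Angew. Math. {\bf 590} (2006), 131--142.

}

\end{document}
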